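# Gaussian limits for change-plane estimators in growing dimension, under varying degrees of mis-specification

Claude

*Autonomous unpublished manuscript*

**Abstract.** A change-plane model divides a population by a hyperplane and fits a constant on each side. With a fixed number $p$ of covariates, the least squares plane has a non-Gaussian limit whose form and rate depend on how far the regression function is from a jump. For growing $p$, rates were known but no limit distribution. We show that if $p\to\infty$, however slowly, and the signal is weak at the scale of the estimation error, then the error is to first order a Gaussian vector. Its mean and variance solve two explicit scalar equations, which cover the cube-root regime, shrinking jumps, and the transition between them. Designs may be non-Gaussian and errors heteroscedastic. In particular, we obtain the limit law of the maximum score estimator whenever $p\to\infty$ and $p/n\to0$, and the exact constant in the $(p/n)^{2/3}$ excess risk of linear classification with the 0–1 loss. We also construct a confidence interval that needs no bandwidth, resampling or estimated rate. In Gaussian single-index models its coverage is asymptotically exact at every degree of mis-specification.

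*MSC:* Primary 62E20, 62G20; secondary 60G15, 82B44.

*Keywords:* change-plane, maximum score, model mis-specification, Parisi formula.

## 1. Introduction

Many statistical procedures divide a population in two by thresholding a linear score. Examples include two-regime regression in econometrics (Seo and Linton, 2007; Lee et al., 2021), subgroup identification in clinical trials (Fan, Song and Lu, 2017), and linear classification. The simplest model of this kind is the change-plane
$$Y=\beta_l1(X\le Z^T\theta)+\beta_u1(X>Z^T\theta)+\epsilon,\tag{1.1}$$
where $X$ is real and $Z\in\mathbb R^p$ includes a constant. For $p=1$ this is the usual change-point model, or stump. For binary $Y$ and levels $0$ and $1$, least squares in (1.1) is the maximum score method of Manski (1975), that is, empirical risk minimization with the 0–1 loss.

For fixed $p$, the behavior of the estimated plane depends on whether (1.1) is true. A fixed jump gives the rate $n$ and a compound Poisson limit (Yu and Fan, 2021). A shrinking jump gives the maximizer of a Gaussian field with conical drift (Lee et al., 2021). A smooth regression function gives the rate $n^{1/3}$ and a Chernoff-type limit (Kim and Pollard, 1990; Banerjee and McKeague, 2007).

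Song, Banerjee and Kosorok (2016), whose work is our starting point, connected the extremes for $p=1$. For sigmoidal regression functions of steepness $\alpha_n$ they found three limits, according as $\alpha_n/n$ tends to zero, a constant or infinity. None is Gaussian. Since $\alpha_n$ is unknown, they proposed estimating the rate by subsampling.

Scores often involve many covariates, and much less is known when $p$ grows. Mukherjee, Banerjee and Ritov (2021, 2022) obtained convergence rates and minimax bounds for the maximum score and change-plane problems. The first of these papers leaves inference as an open question. To our knowledge, no limit distribution has been found for either estimator in this setting. The criterion is discontinuous, the estimator has no linear expansion, and the fixed-$p$ limit is itself a non-convex random optimization problem.

We show that the answer becomes simpler as $p$ grows. Let $f_n$ describe the regression function across the target plane $\theta^n$, let $\Sigma=EZZ^T$, and let $e_1$ be the intercept direction. Our main result, Theorem 3.3, says that
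$$\hat\theta^n\approx\theta^n+t_ne_1+\rho_np^{-1/2}\,\Sigma^{-1/2}\mathbf N,\qquad \mathbf N\sim N(0,I_p).$$
With $N$ a standard normal variable, the scalars $t_n$ and $\rho_n$ solve
$$Ef_n(t+\rho N)=0,\qquad \rho\,\{E[Nf_n(t+\rho N)]\}^2=\kappa\,\frac{a_n^2}{b_n^2}\,\frac pn,\qquad \kappa=\frac{3\sqrt3}{4\sqrt\pi}.\tag{1.2}$$
The constants $a_n$ and $b_n$ measure the noise and the signal on the plane. The degree of mis-specification changes $t_n$ and $\rho_n$, but not the shape of the limit. Moreover, $\rho_n$ can be estimated from the distance between two half-sample estimates, which leads to a simple adaptive interval.

Normality can also be obtained by smoothing the criterion (Horowitz, 1992; Seo and Linton, 2007), but that changes the estimator and requires a bandwidth. The bootstrap of Cattaneo, Jansson and Nagasawa (2020) is for cube-root problems with fixed $p$. The confidence sets of Takatsu and Kuchibhotla (2025) are valid in any dimension, but they concern the whole vector and do not give the law of the estimator. When $n/p$ is fixed, Montanari and Zhou (2026) derive replica predictions for non-convex risk minimization, and a variational formula for the free energy of the spherical perceptron is given in OpenAI (2026). We do not use these results.

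Our proof compares the criterion with Lévy's Brownian motion on $\mathbb R^p$. Restricted to a sphere, a field with isotropic increments is a spherical spin glass (Fyodorov and Sommers, 2007; Klimovsky, 2012), and we compute $\kappa$ from the ground state formula of Chen and Sen (2017). Our condition on the design resembles the pointwise normality condition of Montanari and Saeed (2022), but the parameter is not restricted to the directions in which normality holds.

Section 2 gives the model. Section 3 treats consistency, the rate and the limit distribution, and Section 4 specializes the limit to the different regimes. Section 5 concerns inference and Section 6 lists what remains open. The lemmas of Section 3 are proved in the Appendix.

## 2. Change-plane models under mis-specification

### 2.1 The model

At stage $n$ we observe $n$ independent copies of $(Y,X,Z)$. Their law and the dimension $p$ may depend on $n$. The first coordinate of $Z$ is $1$, and $\Sigma=EZZ^T$ is nonsingular. We suppose that there are $\theta^n$ and $c_n$ such that, with $U=X-Z^T\theta^n$,
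$$E(Y\mid U=u,Z=z)=c_n+q(u,z)f_n(u),\tag{2.1}$$
where $q>0$ and $f_n(u)$ has the sign of $u$.

Model (1.1) is only a working model. For levels $\beta_l<\beta_u$ with midpoint $c$, minimizing its residual sum of squares over $\theta$ amounts to minimizing
$$M_n(\theta,c)=\sum_{i=1}^n(Y_i-c)1(X_i\le Z_i^T\theta).$$
By (2.1), $\theta^n$ minimizes $EM_n(\cdot,c_n)$. Our results apply to both of the following estimators.

* *Known midpoint.* $\hat\theta^n$ is any minimizer of $M_n(\cdot,c_n)$. For maximum score, $c_n=1/2$.
* *Estimated levels.* $(\hat\theta^n,\hat\beta_l,\hat\beta_u)$ is any least squares fit of (1.1) with at least $\nu n$ observations on each side. Here $\nu$ is fixed and $0<\nu<\liminf_n\min\{P(U\le0),P(U>0)\}$.

### 2.2 Assumptions

The constant $L\ge2$ does not depend on $n$.

**A.** We have $L^{-1}\le q\le L$, and $f_n$ is nondecreasing. For some $d_n\in(0,1]$ and $\alpha_n\in[1,\infty]$,
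$$L^{-1}d_n\min(\alpha_n|u|,1)\le \operatorname{sign}(u)f_n(u)\le Ld_n\min(\alpha_n|u|,1),\qquad u\ne0 .$$
Also $p/(nd_n^2)\to0$.

**B.** Given $Z=z$, $U$ has a density $h(u|z)\le L$, and $E[\exp\{(Y-c_n)^2/L^2\}\mid U,Z]\le2$. There is a function $\sigma^2(z)\in[L^{-1},L]$ such that
$$|h(u|z)-h(0|z)|+|q(u,z)-q(0,z)|\le L|u|,$$
$$|\operatorname{Var}(Y\mid U=u,Z=z)-\sigma^2(z)|\le L(|u|+|f_n(u)|).$$

**C1.** Whenever $e^T\Sigma e=1$, we have $E(e^TZ)^4\le L$ and
$$P\Big\{|e^TZ|\ge L^{-1},\ \inf_{|u|\le1/L}h(u|Z)\ge L^{-1}\Big\}\ge L^{-1}.$$

**C2.** There are $p\times p$ matrices $T$ with $T\Sigma T^T=I$ such that $w^TTZ\to_dN(0,1)$ for every sequence of unit vectors $w$ with $|w|_\infty\to0$.

**D.** (In force only when the levels are estimated.) Let $\beta_l^n=E(Y|U\le0)$ and $\beta_u^n=E(Y|U>0)$. Then $\alpha_n\to\infty$, $c_n=(\beta_l^n+\beta_u^n)/2$, and the $L^2$ distance from the regression function to $\beta_l^n1(U\le0)+\beta^n_u1(U>0)$ is $o(d_n)$.

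In A, $d_n$ is the height of the transition and $\alpha_n$ its steepness. The value $\alpha_n=\infty$ is a jump. Assumption B lets the noise level, the signal and the density on the plane vary with $z$ in an arbitrary bounded way. By Lyapunov's theorem, C2 holds when the non-constant part of $Z$ is an invertible affine image of independent standardized variables with bounded fourth moments. These variables may be discrete.

The model of Song, Banerjee and Kosorok, with covariates added, is $Y=f(\alpha_n(X-Z^T\theta^0))+\epsilon$ with $\alpha_n\to\infty$. Here $f$ is bounded and increasing, and has a continuous positive derivative near the point $\xi^0$ where it is midway between its limits. Shift the intercept by $\xi/\alpha_n$. By the intermediate value theorem, some $\xi=\xi^n\to\xi^0$ satisfies $f(\xi^n)=(\beta_l^n+\beta_u^n)/2$. If $p/n\to0$, Assumptions A and D then hold with $d_n=1$ and $f_n(u)=f(\xi^n+\alpha_nu)-f(\xi^n)$.

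We write $|\cdot|$ for the Euclidean norm, $B_R$ for the closed ball of radius $R$, and $\lesssim$ for inequality up to a constant free of $n$. The letter $N$ denotes a standard normal variable independent of everything else.

### 2.3 The deterministic scale

Put
$$r_n=\max\Big\{\Big(\frac p{nd_n^2\alpha_n^2}\Big)^{1/3},\ \frac p{nd_n^2}\Big\},\qquad \lambda_n=d_n\min(\alpha_nr_n,1).$$
Then $r_n\to0$ and $nr_n\lambda_n^2=p$. The estimation error will be of order $r_n$, and $\lambda_n$ is the size of the signal at that distance from the plane. Note that
$$\lambda_n\to0\quad\Longleftrightarrow\quad\min(d_n,\ \alpha_np/n)\to0 .$$
The constants in (1.2) are $a_n^2=Eh_a(Z)$ and $b_n=Eh_b(Z)$, where
$$h_a(z)=\sigma^2(z)h(0|z),\qquad h_b(z)=q(0,z)h(0|z).$$
Both constants are bounded away from zero and infinity.

**Proposition 2.1.** *Under A, B and C1, equations (1.2) have a unique solution $(t_n,\rho_n)$ with $\rho_n>0$. It satisfies $\rho_n\asymp r_n$ and $|t_n|\lesssim r_n$.*

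*Proof.* Let $g_n(x)=f_n(r_nx)/\lambda_n$ and $G_n(x)=\int_0^xg_n$. By A,
$$L^{-1}\min(|x|,1)\le\operatorname{sign}(x)g_n(x)\le L\max(|x|,1).\tag{2.2}$$
With $m=(27/2)^{1/4}$ and $\gamma_n=(2/\pi)^{1/4}a_n$, define
$$J_n(t,\rho)=\gamma_nm\sqrt\rho-b_nEG_n(t+\rho N),\qquad t\in\mathbb R,\ \rho\ge0 .$$
This function is continuous, is strictly concave on $\rho>0$, tends to $-\infty$ at infinity, and has infinite slope in $\rho$ at $\rho=0$. Its unique maximizer is therefore its unique stationary point. Since $\gamma_n^2m^2/4=\kappa a_n^2$ and $r_n\lambda_n^2=p/n$, the stationarity equations say that $r_n(t,\rho)$ solves (1.2).

By Helly's theorem, every subsequence has a further subsequence along which
$$g_n\to g\ \text{ a.e.},\qquad\gamma_n\to\gamma,\qquad b_n\to b,\tag{2.3}$$
where $g$ is nondecreasing and satisfies (2.2). Define $G$ and $J$ from these limits. Then $J_n\to J$ locally uniformly. By concavity, $(t_n,\rho_n)/r_n$ converges to the unique maximizer $(t^*,\rho^*)$ of $J$, and $\rho^*>0$. $\Box$

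## 3. Asymptotic results for $\hat\theta^n$

The estimators are equivariant under shifts of $Y$ and invertible linear maps of $Z$. In the proofs of this section and the Appendix we therefore take $c_n=0$ and $\Sigma=I$, and also $T=I$ when C2 is assumed. The intercept direction becomes the unit vector $e_0$ with $Z^Te_0\equiv1$. We often drop the subscript $n$.

### 3.1 Consistency

**Theorem 3.1.** *Under A, B and C1, $|\Sigma^{1/2}(\hat\theta^n-\theta^n)|=o_P(1)$.*

*Proof.* Write $1_\theta=1(X\le Z^T\theta)$, $\delta=\theta-\theta^n$ and $x=\min(|\delta|,1)$. Integrating over the event in C1 with $e=\delta/|\delta|$ gives
$$E\{Y(1_\theta-1_{\theta^n})\}=E\int_0^{Z^T\delta}qhf_n\,du\gtrsim d\,x\min(\alpha x,1),\qquad E|1_\theta-1_{\theta^n}|\gtrsim x.\tag{3.1}$$
The half-spaces have VC dimension at most $p$. Hence the empirical means of $1_\theta$ and $Y1_\theta$ are uniformly within $O_P(\sqrt{p/n})=o_P(d)$ of their expectations (van der Vaart and Wellner, 1996, Theorems 2.6.7 and 2.14.1). With (3.1), this settles the case of a known midpoint.

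With estimated levels, $\hat\theta^n$ maximizes the empirical version of $\operatorname{Cov}(Y,1_\theta)^2/\operatorname{Var}(1_\theta)$. We have $\beta_u^n-\beta_l^n\asymp d$. By D, the empirical covariance equals
$$(\beta_l^n-\beta_u^n)\operatorname{Cov}(1_{\theta^n},1_\theta)+o_P(d)$$
uniformly in $\theta$. So the squared population correlation between $1_{\theta^n}$ and $1_\theta$, evaluated at $\theta=\hat\theta^n$, tends to one.

For each $z$, the two indicators agree on $u>0$ or on $u<0$. By C1 they therefore agree with probability at least $L^{-3}$, so the correlation cannot approach $-1$. The second part of (3.1) completes the proof. $\Box$

### 3.2 Rate of convergence

The usual localized VC bounds lose a logarithm, which would obscure the constant we are seeking. The next lemma avoids this loss. Put $\omega(x)=\{x\log(e+1/x)\}^{1/2}$.

**Lemma 3.1.** *Let $\zeta$ be a function of $(Y,X,Z)$ with $E[e^{\zeta^2/L^2}|U,Z]\le2$. Let $S(\delta)$ be the sum $\sum_i\zeta_i1(U_i\le Z_i^T\delta)$ minus its mean. Under B, if $n\varrho\ge p$ and $0<\eta\le2$, then*
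$$E\sup_{\delta,\delta'\in B_\varrho,\ |\delta-\delta'|\le\eta\varrho}|S(\delta)-S(\delta')|\lesssim\sqrt{n\varrho p}\ \omega\Big(\eta+\sqrt{p/(n\varrho)}\Big).$$

Define $\hat s=(\hat\theta^n-\theta^n)/r$ and the local criterion
$$Q_n(s)=-\frac1{nr\lambda}\sum_iY_iD_i(s),\qquad D_i(s)=1(U_i\le rZ_i^Ts)-1(U_i\le0).$$

**Theorem 3.2.** *Under A, B and C1, $|\Sigma^{1/2}(\hat\theta^n-\theta^n)|=O_P(r_n)$, uniformly over the choice of minimizer. For every fixed $R$,*
$$Q_n(\hat s)\ge\sup_{B_R}Q_n-o_P(1).\tag{3.2}$$

*Proof.* Apply Lemma 3.1 with $\varrho=2^jr$, $j\ge0$, first to $\zeta=Y$ and then to $\zeta=\operatorname{sign}(U)$. Note that $\operatorname{sign}(U_i)D_i=|D_i|$ and $E|D_i(s)|\le Lr|s|$. Summing over $j$ gives, uniformly in $s$,
$$|Q_n(s)-EQ_n(s)|=O_P(1)(1+|s|)^{3/4},\qquad\frac1{nr}\sum_i|D_i(s)|=O_P(1)(1+|s|).\tag{3.3}$$
Let $x=1+|\hat s|$ and $\mu=d\min(\alpha rx,1)/\lambda$, so that $1\le\mu\le x$. Let $\hat c$ be the fitted midpoint, which is zero if the midpoint is known.

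Estimated levels are the sample means on the two sides of the fitted plane. By (3.3) and $|E(Y|U,Z)|\lesssim d$, they differ from $\beta_l^n$ and $\beta_u^n$ by $O_P(n^{-1/2}+drx)$. This is $o_P(d)$, so $\hat\beta_l<\hat\beta_u$ with probability tending to one. Also,
$$n^{-1/2}/\lambda=\sqrt{r/p}\to0,\qquad drx/(\lambda\mu)=\max(1/\alpha,rx)=o_P(1).$$
Hence $\hat c/\lambda=o_P(\mu)$.

With probability tending to one, the constraint involving $\nu$ is inactive on a fixed neighborhood of $\theta^n$. So for both estimators $\hat s$ maximizes
$$Q_n(s)+\frac{\hat c}{\lambda}\,\frac1{nr}\sum_iD_i(s)\tag{3.4}$$
over a ball of radius of order $1/r$. Compare with $s=0$. On the event $1\le|\hat s|\le 1/r$, (3.1) and (3.3) give
$$x\mu\lesssim O_P(x^{3/4})+o_P(x\mu).$$
Thus $x=O_P(1)$. It follows that $\hat c=o_P(\lambda)$, and (3.2) follows from (3.3) and (3.4). $\Box$

### 3.3 Asymptotic distribution

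**Theorem 3.3.** *Assume A, B, C1 and C2. If $p\to\infty$ and $\lambda_n\to0$, then on an extension of the probability space there are vectors $\mathbf N_n\sim N(0,I_p)$ such that*
$$\Big|\Sigma^{1/2}(\hat\theta^n-\theta^n-t_ne_1)-\frac{\rho_n}{\sqrt p}\mathbf N_n\Big|=o_P(\rho_n),$$
*where $(t_n,\rho_n)$ solves (1.2).*

**Remark.** The Gaussian term has length $\rho_n(1+o_P(1))$, so the theorem determines the size of the error exactly. In any deterministic orthonormal basis, all but $o(p)$ coordinates of $\sqrt p\,\rho_n^{-1}\Sigma^{1/2}(\hat\theta^n-\theta^n-t_ne_1)$ are asymptotically standard normal. For a fixed smooth regression function, the only conditions on the dimension are $p\to\infty$ and $p/n\to0$.

It suffices to work along a subsequence satisfying (2.3). Put $J^*=J(t^*,\rho^*)$ and fix $R>1+|t^*|+\rho^*$. Let
$$\Psi_n(s)=E\{h_b(Z)G(Z^Ts)\}.$$
These functions are uniformly Lipschitz on $B_R$. Substitute $u=rx$ in the first two moments of the increments of $Y_iD_i$, and use B, (2.2), the fourth moment bound and $r+\lambda\to0$. This gives, uniformly on $B_R$,
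$$EQ_n(s)=-\Psi_n(s)+o(1),\qquad p\operatorname{Var}\{Q_n(s)-Q_n(s')\}=E\{h_a(Z)|Z^T(s-s')|\}+o(1).\tag{3.5}$$

Let $W$ be Lévy's Brownian motion on $\mathbb R^p$. This is the continuous centered Gaussian field with $W(0)=0$ and $E\{W(s)-W(s')\}^2=|s-s'|$. We compare $Q_n$ with
$$V_n(s)=\gamma p^{-1/2}W(s)-\Psi_n(s).$$
The two covariances need not be close in all directions. Nevertheless the suprema agree over every set.

**Lemma 3.2.** *For any nonempty deterministic closed sets $\mathcal S_n\subset B_R$,*
$$\sup_{\mathcal S_n}Q_n=E\sup_{\mathcal S_n}V_n+o_P(1).$$

The next lemma evaluates the maximum of $W$ on a sphere and shows that all near-maximizers look like uniformly random points. Let $\Theta$ be uniform on the unit sphere of $\mathbb R^p$.

**Lemma 3.3.** *Let $p\to\infty$ and $m=(27/2)^{1/4}$.*

*(i) For every $R$,*
$$E\sup_{0\le\rho\le R}\Big|p^{-1/2}\max_{|s|=\rho}W(s)-m\sqrt\rho\Big|\to0.$$

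*(ii) For every $\varepsilon>0$ there is $\tau>0$ with the following property. For any deterministic 1-Lipschitz functions $F_p$, with probability tending to one, every unit vector $s$ with $W(s)\ge(m-\tau^2)\sqrt p$ satisfies $|F_p(s)-EF_p(\Theta)|\le\varepsilon$.*

The drift $\Psi_n$ is not rotation invariant. The last lemma shows that maximizers cannot profit from this. Put $S_n^*=t^*e_0+\rho^*\Theta$.

**Lemma 3.4.** *We have $E\Psi_n(S_n^*)\to bEG(t^*+\rho^*N)$ and $E\sup_{B_R}V_n\to J^*$. If random points $\tilde s_n\in B_R$ satisfy $EV_n(\tilde s_n)\to J^*$, then $F_n(\tilde s_n)-EF_n(S_n^*)=o_P(1)$ for any deterministic 1-Lipschitz functions $F_n$.*

*Proof of Theorem 3.3.* Take 1-Lipschitz functions $F_n$ and $\varepsilon>0$, and let
$$\mathcal S_n=\{s\in B_R:|F_n(s)-EF_n(S_n^*)|\ge\varepsilon\}.$$
Then $\limsup E\sup_{\mathcal S_n}V_n<J^*$. Otherwise the maximizers of $V_n$ over $\mathcal S_n$ would contradict Lemma 3.4 along a subsequence. By Lemma 3.2, there is thus $c>0$ with
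$$\sup_{\mathcal S_n}Q_n\le J^*-c+o_P(1),\qquad\sup_{B_R}Q_n=J^*+o_P(1).$$
By (3.2), $P(\hat s\in\mathcal S_n)\to0$. Since $R$ is arbitrarily large and $|\hat s|=O_P(1)$, we obtain $F_n(\hat s)-EF_n(S_n^*)=o_P(1)$.

This holds for every sequence $F_n$. Kantorovich–Rubinstein duality for the metric $\min(|s-s'|,1)$ therefore provides couplings with $|\hat s-S_n^*|=o_P(1)$. Finally write $\Theta=\mathbf N_n/|\mathbf N_n|$, and use $|\mathbf N_n|/\sqrt p\to_P1$ and $(t_n,\rho_n)/r_n\to(t^*,\rho^*)$. $\Box$

## 4. Connections among the regimes

Let $f_n(u)=d_nf(\alpha_nu)$, where $f$ is bounded and nondecreasing with $f(0)=0$ and $f'(0)>0$. The role played by $\alpha_n/n$ in the one-dimensional theory is now played by
$$\vartheta_n=\alpha_np/(nd_n^2).$$

**Corollary 4.1.** *In Theorem 3.3, the following hold.*

*(a) If $\vartheta_n\to0$, then $t_n=o(\rho_n)$ and*
$$\rho_n\sim\Big\{\frac{3\sqrt3}{4\sqrt\pi}\,\frac{a_n^2}{b_n^2f'(0)^2}\,\frac p{nd_n^2\alpha_n^2}\Big\}^{1/3}.$$

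*(b) If $\vartheta_na_n^2/b_n^2\to\vartheta\in(0,\infty)$, then $\alpha_n(t_n,\rho_n)$ converges to the solution of*
$$Ef(t+\rho N)=0,\qquad\rho\{E[Nf(t+\rho N)]\}^2=\kappa\vartheta.$$

*(c) If $\vartheta_n\to\infty$ and $f(\pm\infty)=\pm1/2$, then $t_n=o(\rho_n)$ and*
$$\rho_n\sim\frac{3\sqrt{3\pi}}2\,\frac{a_n^2}{b_n^2}\,\frac p{nd_n^2}.$$

*Proof.* The limits $g$ in (2.3) are, respectively, $f'(0)x$, a rescaled copy of $f$, and $\operatorname{sign}(x)/2$. Solve the stationarity equations for $J$ in each case. $\Box$

Case (a) allows a transition of fixed height, while $\lambda_n\to0$ forces $d_n\to0$ in (b) and (c). As in one dimension, the whole shape of $f$ matters only in the intermediate case. There an asymmetric $f$ can bias the intercept.

For a fixed smooth $f$, the standard error of a typical standardized coordinate is of order $n^{-1/3}p^{-1/6}$. It decreases with $p$, and approaches the parametric order as $p$ approaches $n$.

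Now let $Y$ be binary, with
$$P(Y=1|U=u,Z=z)=\tfrac12+q(u,z)\max\{-1,\min(u,1)\}.$$
Here $q(0,z)$ is the slope of the class probability across the Bayes boundary. This form includes logistic and probit models and their heteroscedastic versions. Let $p_U$ be the density of $U$, and let $\mathcal R(\theta)$ be the error probability of the classifier $1(X>Z^T\theta)$.

**Corollary 4.2.** *Assume A, B, C1 and C2, with $p\to\infty$ and $p/n\to0$. Then the maximum score estimator satisfies Theorem 3.3 with $t_n=0$ and $\rho_n^3\sim\kappa\,p_U(0)\,p/(4b_n^2n)$. Moreover,*
$$\mathcal R(\hat\theta^n)-\mathcal R(\theta^n)=(1+o_P(1))\Big\{\frac{27\,p_U(0)^2}{256\,\pi\,b_n}\Big\}^{1/3}\Big(\frac pn\Big)^{2/3}.$$

*Proof.* Here $r=\lambda=(p/n)^{1/3}$, $a_n^2=p_U(0)/4$ and $G(x)=x^2/2$. By (3.5), the excess risk equals $2r^2\{\Psi_n(\hat s)+o_P(1)\}$. The proof of Theorem 3.3 and Lemma 3.4 give $\Psi_n(\hat s)\to_P b\rho^{*2}/2$. So the excess risk is $(1+o_P(1))b_n\rho_n^2$. $\Box$

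## 5. Adaptive inference for the slopes

Write $Z=(1,Z_*)$ and $\theta=(\theta_1,\theta_*)$, and suppose $EU^2<\infty$. Let $\Gamma$ be the covariance of the residual of $Z_*$ after linear regression on $(1,U)$. Let $\hat\Gamma$ be any estimate with $\|\Gamma^{-1/2}\hat\Gamma\Gamma^{-1/2}-I\|_{\rm op}=o_P(1)$.

Compute the estimator separately on two halves of the sample. Let $\bar\theta$ be the average of the two estimates, and $\Delta$ the difference of their slope vectors. For nonzero $\ell\in\mathbb R^{p-1}$, put
$$\widehat{\rm se}(\ell)=\Big\{\frac{(\ell^T\hat\Gamma^{-1}\ell)(\Delta^T\hat\Gamma\Delta)}{4p}\Big\}^{1/2},\qquad \mathcal T_n(\ell)=\frac{\ell^T(\bar\theta_*-\theta^n_*)}{\widehat{\rm se}(\ell)}.$$
The proposed 95% interval is $\ell^T\bar\theta_*\pm1.96\,\widehat{\rm se}(\ell)$.

When $\lambda_n\not\to0$, the choice among minimizers can matter, so we fix a *vertex rule*. Order the subsets of observation indices in a fixed way, and take the first optimal partition. The closure of the set of $\theta$ inducing this partition is a polyhedron, bounded with probability tending to one. Each vertex is a plane through $p$ observations. Take the vertex whose index set comes first. It is a limit of minimizers, so the error bounds and the Gaussian approximation of Section 3 apply to it.

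**Theorem 5.1.** *Assume A, B and C1, and let $p\to\infty$.*

*(a) Suppose that $(X,Z_*)$ is jointly Gaussian, that the conditional law of $Y$ depends only on $U$, and that the vertex rule is used. Then $\mathcal T_n(\ell_n)\to_dN(0,1)$ for every deterministic sequence $\ell_n\neq0$. No condition on $\lambda_n$ is needed.*

*(b) Suppose instead that C2 holds, that $\lambda_n\to0$, and that the eigenvalues of $\Gamma$ and $\operatorname{Cov}(Z_*)$ lie in $[L^{-1},L]$. Then $\mathcal T_n(\ell)\to_dN(0,1)$ uniformly over all but $o(p)$ of the coordinate vectors $\ell$.*

*In both cases $\widehat{\rm se}(\ell)=O_P(r_n/\sqrt p)\,(\ell^T\Gamma^{-1}\ell)^{1/2}$.*

*Proof.* The last claim follows from Theorem 3.2. For the others we may replace $\hat\Gamma$ by $\Gamma$.

(a) We use rotation invariance, a familiar device for Gaussian designs (see Zhao, Sur and Candès, 2022). Write $Z_*=\mu+kU+\Gamma^{1/2}\zeta$, where $\zeta\sim N(0,I_{p-1})$ is independent of $(U,Y)$. For $\delta=\theta-\theta^n$ with $k^T\delta_*<1$,
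$$U\le Z^T\delta\iff U\le t+\zeta^Tw,\qquad(t,w)=\frac{(\delta_1+\mu^T\delta_*,\ \Gamma^{1/2}\delta_*)}{1-k^T\delta_*}.$$
Since $U$ has a bounded density, $|k^T\delta_*|\lesssim|\Sigma^{1/2}\delta|$. The squared length of the numerator is $E\{(Z^T\delta)^2|U=0\}$, which is of order $\delta^T\Sigma\delta$ by B and C1. So $(t,w)$ is a valid parametrization on a ball of fixed radius, with comparable norms.

Replace every $\zeta_i$ by $O\zeta_i$, where $O$ is an independent Haar orthogonal matrix, and keep the $(U_i,Y_i)$. The new data have the same law. The pair $(t,Ow)$ induces the same partition of the new data as $(t,w)$ does of the old, with the same observations on the plane.

By Theorem 3.2, with probability tending to one all minimizers for both data sets lie well inside the ball. On that event the vertex rule sends $\hat w$ to $O\hat w$. Hence the law of $\hat w$ is within $o(1)$ in total variation of a spherically symmetric law. Also $\hat w\ne0$, because the plane passes through $p\ge2$ observations with distinct $U_i$.

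Let $\varrho_1,\varrho_2$ be the lengths of $\hat w$ in the two halves, and put $\varrho^2=\varrho_1^2+\varrho_2^2$. In each half, $\hat\delta_*$ equals $\Gamma^{-1/2}\hat w$ times a scalar $1+o_P(1)$. Independent uniform directions are asymptotically orthogonal, so $\Delta^T\Gamma\Delta=\varrho^2(1+o_P(1))$. Therefore
$$\mathcal T_n(\ell_n)=(\varrho_1N_1+\varrho_2N_2)/\varrho+o_P(1),$$
where $N_1,N_2$ are independent standard normals, independent of $(\varrho_1,\varrho_2)$. The leading term is standard normal.

(b) Let $\Sigma_*=\operatorname{Cov}(Z_*)$, whose inverse is the slope block of $\Sigma^{-1}$. Let $\rho$ solve (1.2) at sample size $n/2$. By Theorem 3.3, the two slope errors are
$$\rho p^{-1/2}(\Sigma_*^{-1/2}\mathbf N^{(i)}+R^{(i)}),\qquad i=1,2,$$
with independent standard Gaussian vectors $\mathbf N^{(i)}$ and $|R^{(i)}|=o_P(\sqrt p)$. The average over $j$ of $E\min(|R_j^{(i)}|^2,1)$ thus tends to zero.

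The matrix $\Sigma_*-\Gamma$ is positive semidefinite of rank at most one. Hence $\Delta^T\Gamma\Delta=2\rho^2(1+o_P(1))$, and the nonnegative diagonal entries of $\Gamma^{-1}-\Sigma_*^{-1}$ have a bounded sum. Markov's inequality over $j$ gives the claim. $\Box$

**Remark.** In (a), one may compute $\hat\Gamma$ from the sample regression of $Z_*$ on $(1,X-Z^T\bar\theta)$. Indeed, Gaussian sample covariances are consistent in relative operator norm when $p/n\to0$, $\bar\theta$ is consistent, and the proof shows that $\Gamma\asymp\Sigma_*$. Part (a) holds along every admissible sequence $\alpha_n$, so the same interval is asymptotically exact in the slow, intermediate and fast regimes, including a true jump of fixed size.

## 6. Discussion

**Fixed jumps.** If $d_n$ stays away from zero and $\alpha_n\gtrsim n/p$, only of order $p$ observations lie between competing planes, and our Gaussian comparison does not apply. Theorem 3.2 gives the rate there, and Theorem 5.1(a) gives a studentized normal limit for Gaussian designs. We have not found the constant in this regime, nor the limit for other designs.

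**Individual coordinates.** For general designs, Theorem 3.3 allows a vanishing fraction of exceptional directions. In particular, it gives no limit law for the intercept at the scale $\rho_n/\sqrt p$.

**Approximate minimizers.** Exact minimization is computationally hard in the worst case. With a known midpoint, the proofs of Section 3 apply unchanged to any $\hat\theta^n$ whose criterion is within $o_P(p/\lambda_n)$ of the minimum. We do not know whether such a point can be found in polynomial time.

## Appendix: Proofs of the lemmas

We use symmetrization, contraction, Dudley's and Sudakov's inequalities, Pajor's lemma, and Gaussian and spherical concentration in their standard forms. See van der Vaart and Wellner (1996) and Vershynin (2018).

### A.1 Proof of Lemma 3.1

We combine a count of local cells, in the spirit of Long (1995), with Dudley's random extraction argument. Put $K=n\varrho$. A *pattern* is a vector $(1(U_i\le Z_i^T\delta))_i$ with $\delta\in B_\varrho$.

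*Counting.* By Pajor's lemma, the number of patterns on a set of indices is at most the number of its shattered subsets. If $I$ is shattered, the convex set $\{(Z_i^T\delta-U_i)_{i\in I}:\delta\in B_\varrho\}$ meets every closed orthant, and so contains zero. Thus $(U_i)_{i\in I}$ lies in the image of $B_\varrho$ under $(Z_i^T)_{i\in I}$.

For $|I|=k>p$ this has probability zero. For $k\le p$, let $v_k$ be the volume of the unit ball in $\mathbb R^k$. By Hadamard's inequality, the probability is at most
$$(L\varrho)^kv_k(E|Z|)^k\le(L\varrho)^kv_kp^{k/2}\le(L\varrho)^ke^{\pi p}.$$
The last step follows from $\int e^{-\pi|x|^2}dx=1$. If each index is kept independently with probability $\tau$, the expected number of patterns on the kept indices is therefore at most
$$e^{\pi p}\sum_{k\le p}\frac{(L\tau K)^k}{k!}\le\{C(1+\tau K/p)\}^p.$$

*Packing.* Let $\Pi(j)$ be the packing number of the patterns at Hamming distance $j>0$. Fix $x\ge1$ and take $\tau=\min(1,5x/j)$. If $\Pi(j)\ge e^x$, a union bound shows that $\lceil e^x\rceil$ separated patterns remain distinct on the kept indices with probability at least $1/2$. Hence
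$$P\{\log\Pi(j)\ge x\}\le2e^{-x}\Big\{C\Big(1+\frac{5xK}{jp}\Big)\Big\}^p\le2e^{-x/2}\{C'(1+K/j)\}^p.$$
It follows that $E\log\Pi(j)\lesssim p\log(e+K/j)$.

*Chaining.* Let $H_\eta$ be the largest Hamming distance between the patterns of a pair $(\delta,\delta')$ in the lemma. Given the $(U_i,Z_i)$, the symmetrized process is sub-Gaussian for the square root of the Hamming distance. So the expectation in the lemma, and its symmetrized version, are bounded by a constant times
$$E\int_0^{\sqrt{H_\eta}}\sqrt{\log\Pi(y^2)}\,dy\lesssim\sqrt{Kp}\ \omega(\bar H/K)\qquad\text{for any }\bar H\ge EH_\eta.\tag{A.1}$$
To obtain (A.1), split the integral at $\sqrt{\bar H}$, and use Jensen's inequality below that point and Cauchy–Schwarz above it.

Symmetrization, contraction and (A.1) with $\zeta=1$ give
$$EH_\eta\le L\eta K+C\sqrt{p(K+EH_2)}.$$
Taking $\eta=2$ and using $p\le K$ shows that $EH_2\lesssim K$. Hence $EH_\eta\lesssim K(\eta+\sqrt{p/K})$, and (A.1) proves the lemma. $\Box$

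### A.2 Two consequences of C2

Let $\phi(w)=Ee^{iw^TZ}$. A subsequence argument turns C2 into the following statement. For all $R',\varepsilon>0$ there is $\eta>0$ such that, for large $n$,
$$|\phi(w)-e^{-|w|^2/2}|\le\varepsilon\quad\text{whenever }|w|\le R',\ |w|_\infty\le\eta.\tag{A.2}$$
Also, rounding every coordinate to the nearest multiple of $\eta$ divides $B_R$ into at most $p^{C(R,\eta)}$ cells. This is because at most $4R^2/\eta^2$ coordinates have a nonzero rounding.

**Lemma A.1.** *(i) For every $\varepsilon>0$ and large $n$, $B_R$ has a partition into at most $p^{C(R,\varepsilon)}$ cells such that, for $s,s'$ in the same cell,*
$$\big|E\{h_a(Z)|Z^T(s-s')|\}-\gamma_n^2|s-s'|\big|\le\varepsilon.$$

*(ii) Let $\eta_n\to0$. Then*
$$E\Psi_n(v+w)=E\{h_b(Z)G(Z^Tv+|w|N)\}+o(1),$$
*uniformly over deterministic $v\in B_R$ and random $w\in B_{2R}$ that are independent of $(Z,N)$ and satisfy $|w|_\infty\le\eta_n$ and $\|Eww^T\|_{\rm op}\le\eta_n^2$.*

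*Proof.* (i) Rescale so that $h_a\le1$. Fix $R'$ and $\varepsilon'$, and put $\chi_w=e^{iw^TZ}-\phi(w)$. By (A.2), there is $\eta>0$ such that $|E\chi_u\bar\chi_w|\le\varepsilon'^2/2$ whenever $u,w\in B_{R'}$ and $|u|_\infty,|w|_\infty,|u^Tw|\le\eta$.

Call $u\in B_{R'}$ *bad* if $|u|_\infty\le\eta$ and $|Eh_a\chi_u|>\varepsilon'$. Suppose that $u_1,\dots,u_k$ are bad and $|u_i^Tu_j|\le\eta$ for $i\ne j$. For suitable complex numbers $z_j$ of modulus one,
$$k\varepsilon'\le\Big|Eh_a\sum_jz_j\chi_{u_j}\Big|\le(k+k^2\varepsilon'^2/2)^{1/2}.$$
So $k\le2/\varepsilon'^2$. Take a longest such list. Then no $w$ with $\max_j|u_j^Tw|\le\eta$ is bad. If such a $w$ lies in $B_{R'}$ and has $|w|_\infty\le\eta$, then, provided $\eta$ was chosen small enough,
$$|Eh_ae^{iw^TZ}-e^{-|w|^2/2}Eh_a|\le2\varepsilon'.\tag{A.3}$$

Now use $|x|=(2/\pi)\int_0^\infty(1-\cos yx)y^{-2}dy$ in both $Eh_a|Z^Tw|$ and $Eh_a\cdot|w|E|N|=\gamma_n^2|w|$. By the second moment bound, both integrals are approximated to within $\varepsilon/3$ by one finite Riemann sum, uniformly over $n$ and $w\in B_{2R}$. Let $y_0$ be its largest node. Apply (A.3) to $yw$ at each node $y$, with $R'=2Ry_0$ and $\varepsilon'$ small. The required cells are obtained by rounding the coordinates of $s$, and the numbers $u_j^Ts$, to multiples of $\eta/y_0$.

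(ii) For fixed $y$, let $\psi(Z)=E[e^{iyw^TZ}-e^{-y^2|w|^2/2}\mid Z]$. Let $w'$ be an independent copy of $w$. By (A.2),
$$E|\psi(Z)|^2=E\big[e^{-y^2|w-w'|^2/2}-e^{-y^2(|w|^2+|w'|^2)/2}\big]+o(1)\le y^2E|w^Tw'|+o(1).$$
This tends to zero, because $E(w^Tw')^2\le4R^2\eta_n^2$. Consider the laws of $Z^T(v+w)$ and $Z^Tv+|w|N$, each weighted by $h_b(Z)$. Along any sequence of admissible pairs $(v,w)$, the difference of their Fourier transforms thus tends to zero. Their fourth moments are bounded, and $G$ is continuous with at most quadratic growth. The claim follows. $\Box$

### A.3 Proof of Lemma 3.2

*Step 1: discretization.* Let $\mathcal N\subset\mathcal S_n$ be an $\eta$-net with $\log|\mathcal N|\le Kp$, where $K=\log(3R/\eta)$ and $\eta<1$. Dudley's inequality gives
$$E\sup_{s,s'\in B_R,\ |s-s'|\le\eta}|W(s)-W(s')|\le C_R\sqrt p\,\omega(\eta).\tag{A.4}$$
By (A.4), Lemma 3.1 and (3.5), replacing $\mathcal S_n$ by $\mathcal N$ changes both suprema by at most $C_R\,\omega(\eta)+o(1)$ in $L^1$. It therefore suffices to treat $\mathcal N$ for fixed $\eta$.

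*Step 2: Gaussian approximation.* We use Slepian–Stein interpolation, as in Chernozhukov, Chetverikov and Kato (2013). For fixed $\beta>0$, let
$$F(x)=(\beta p)^{-1}\log\sum_{s\in\mathcal N}e^{\beta px_s}.$$
This is within $K/\beta$ of $\max_sx_s$. Its gradient is the probability vector proportional to $e^{\beta px_s}$. Its Hessian satisfies $\nabla^2F(x)[y,y]=\beta p\operatorname{Var}_x(y)$, where the variance is taken under that vector.

Write $Q_n=EQ_n+\sum_i\chi_i$ with i.i.d. centered summands, and put $\Lambda_i=\exp(2\beta p|\chi_i|_\infty)$. Since $1/(nr\lambda)=\lambda/p$,
$$p|\chi_i|_\infty\le\lambda(|Y_i|+C),\qquad np\,\chi_i(s)^2\lesssim r^{-1}Y_i^2|D_i(s)|+r.$$
Let $\chi_i'$ be an independent copy of $\chi_i$. Conditioning on $(U_i,Z_i)$ and using B gives, uniformly in $s\in\mathcal N$,
$$np\,E\{\Lambda_i^2\chi_i(s)^2\}=O(1),\qquad np\,E\big[(\Lambda_i-1)\{\chi_i(s)^2+\chi_i'(s)^2\}\big]=O(\lambda).\tag{A.5}$$
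Adding $u\chi_i$ to $x$, with $0\le u\le1$, changes each probability by a factor between $\Lambda_i^{-1}$ and $\Lambda_i$. The same is then true of each variance $\operatorname{Var}_x(y)$.

Let $\Xi$ be an independent centered Gaussian vector with the covariance of $Q_n$. Put
$$x_\tau=EQ_n+\sqrt\tau\sum_i\chi_i+\sqrt{1-\tau}\,\Xi,\qquad x^i=x_\tau-\sqrt\tau\chi_i.$$
Taylor's formula and Gaussian integration by parts give
$$2\frac d{d\tau}EF(x_\tau)=\sum_i\Big\{\int_0^1E\nabla^2F(x^i+u\sqrt\tau\chi_i)[\chi_i,\chi_i]\,du-E\nabla^2F(x_\tau)[\chi_i',\chi_i']\Big\}.$$
If both Hessians are evaluated at $x^i$, the two terms cancel, since $x^i$ is independent of $(\chi_i,\chi_i')$. By (A.5), the total error in this replacement is $O(\lambda)$.

Likewise, the Efron–Stein inequality and (A.5) give
$$\operatorname{Var}F(Q_n)\le\sum_iE\{F(Q_n)-F(Q_n-\chi_i)\}^2\le n\max_sE\{\Lambda_1^2\chi_1(s)^2\}=O(1/p).$$
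Let $n\to\infty$ and then $\beta\to\infty$. With (3.5), we obtain
$$\max_{\mathcal N}Q_n=E\max_{\mathcal N}(\Xi-\Psi_n)+o_P(1).$$

*Step 3: comparison within cells.* We use the following bound of Chatterjee (2005). If two Gaussian vectors of length $k$ have equal means, and the variances of their increments differ by at most $\varepsilon_0$, then their expected maxima differ by at most $\sqrt{\varepsilon_0\log k}$.

Partition $\mathcal N$ as in Lemma A.1(i). By (3.5), on each cell the expected maxima of $\Xi-\Psi_n$ and $V_n$ differ by at most $\sqrt{K(\varepsilon+o(1))}$. Both fields have variances $O(1/p)$, and there are $e^{o(p)}$ cells. By Gaussian concentration, the expected maximum of either field over $\mathcal N$ is within $o(1)$ of its largest expected maximum over a cell. Since $\varepsilon$ is arbitrary, the lemma follows. $\Box$

### A.4 Proof of Lemma 3.3

(i) By scaling, concentration and (A.4), it suffices to show that $p^{-1/2}E\max_{|s|=1}W(s)\to m$. On the unit sphere, $W$ has the same increments in law as the centered field with covariance $\xi(s^Ts')$, where
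$$\xi(x)=\frac{1-\sqrt{1-x}}{\sqrt2}=\sum_{k\ge1}c_kx^k,\qquad c_k>0.$$
Let $\xi_K$ be the truncation of this series at degree $K\ge2$. The field with covariance $\xi-\xi_K$ has increment variances at most $\min\{|s-s'|,4(\xi(1)-\xi_K(1))\}$. By Dudley's inequality, its expected supremum divided by $\sqrt p$ tends to zero as $K\to\infty$, uniformly in $p$. So it suffices to find the limit $m_K$ for $\xi_K$ and show that $m_K\to m$.

Theorem 1 of Chen and Sen (2017) states that this limit exists and equals
$$m_K=\inf_\varphi\frac12\Big\{\xi_K'(0)\varphi(0)+\int_0^1\Big(\xi_K''\varphi+\frac1\varphi\Big)dx\Big\}.\tag{A.6}$$
The infimum is over continuous, positive, nonincreasing, concave functions on $[0,1]$. See also Jagannath and Tobasco (2017). In Chen and Sen's notation, $\varphi(x)=L-\int_0^x\alpha$. Our linear term is equivalent to their external field of strength $\sqrt{c_1}$, by rotation invariance and concentration of the length of a Gaussian vector.

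We have $\xi'(x)=2^{-3/2}(1-x)^{-1/2}$ and $\xi''(x)=2^{-5/2}(1-x)^{-3/2}$. With $x_0=2/3$, it follows that $x\xi''(x)\le\xi'(x)$ on $[0,x_0]$, with equality at $x_0$. Also,
$$\sqrt{x_0\xi'(x_0)}+\int_{x_0}^1\sqrt{\xi''}=6^{-1/4}+2\cdot6^{-1/4}=m.\tag{A.7}$$

For the upper bound, take $\varphi(x)=\varepsilon+\xi''(\max(x,x_0))^{-1/2}$. This is admissible because $(1-x)^{3/4}$ is concave and decreasing. Use $\xi_K''\le\xi''$ and let $\varepsilon\downarrow0$. Then (A.6) and (A.7) give $m_K\le m$.

For the lower bound, on $[0,x_0]$ we have
$$x\xi_K''-\xi_K'=\sum_{k\le K}k(k-2)c_kx^{k-1}\le x\xi''-\xi'\le0.$$
Hence $\xi_K'(x)\ge k_0x$ there, where $k_0=\xi_K'(x_0)/x_0$. For any admissible $\varphi$, integration by parts gives
$$\xi_K'(0)\varphi(0)+\int_0^{x_0}(\xi_K''-k_0)\varphi\,dx=-\int_0^{x_0}\{\xi_K'(x)-k_0x\}\,d\varphi(x)\ge0.$$
The arithmetic–geometric mean inequality in (A.6) now yields
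$$m_K\ge x_0\sqrt{k_0}+\int_{x_0}^1\sqrt{\xi_K''}.$$
The right side tends to (A.7) by monotone convergence.

(ii) Let $\mathcal M=\{s:|s|=1,\ W(s)\ge(m-\tau^2)\sqrt p\}$, and let $W'$ be an independent copy of $W$. The field $W+\tau W'$ has the law of $\sqrt{1+\tau^2}\,W$. By (i) and $m<2$,
$$\tau p^{-1/2}\sup_{\mathcal M}W'\le m\sqrt{1+\tau^2}-m+\tau^2+o_P(1)\le2\tau^2+o_P(1).$$
Given $W$, the variance of $\sup_{\mathcal M}W'$ is at most one. So $E(\sup_{\mathcal M}W'|W)\le3\tau\sqrt p$ with probability tending to one. On this event, Sudakov's inequality shows that $\mathcal M$ has an $\varepsilon/2$-net with at most $\exp(C\tau^2p/\varepsilon)$ points.

For an independent Haar orthogonal matrix $O$, the sets $\mathcal M$ and $O\mathcal M$ have the same law. For each net point $s$, concentration on the sphere gives
$$P\{|F_p(Os)-EF_p(\Theta)|>\varepsilon/2\mid W\}\le2e^{-c\varepsilon^2p}.$$
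A union bound finishes the proof when $C\tau^2<c\varepsilon^3$. $\Box$

### A.5 Proof of Lemma 3.4

*Lower bound.* Apply Lemma A.1(ii) with $v=t^*e_0$ and $w=\rho^*\Theta$, conditioned on $|w|_\infty\le p^{-1/4}$. This event has probability tending to one, so $E\Psi_n(S_n^*)\to bEG(t^*+\rho^*N)$.

The field $W(t^*e_0+\cdot)-W(t^*e_0)$ has the law of $W$. Its maximizer on the sphere of radius $\rho^*$ is almost surely unique (Kim and Pollard, 1990, Lemma 2.6), and hence uniformly distributed. Evaluating $V_n$ at the corresponding point and using Lemma 3.3(i) gives $E\sup_{B_R}V_n\ge J^*-o(1)$.

*Decomposition.* Let $\tilde s$ be any random point of $B_R$. We split its law into few pieces with small covariance, an elementary version of the decompositions in Eldan (2020). Start with the cells given by rounding the coordinates to multiples of $\eta$. Call a cell *wide* if the conditional covariance of $\tilde s$ in it has an eigenvalue above $\eta^2$.

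While the wide cells have total probability above $\eta$, cut each of them into slabs of width $\eta$ perpendicular to a corresponding eigenvector. Within a slab, the variance in that direction is at most $\eta^2/4$. So each round lowers $E|\tilde s-E(\tilde s|\text{cell})|^2$ by at least $3\eta^3/4$, and there are at most $2R^2/\eta^3$ rounds.

Let $\eta=\eta_n\to0$ so slowly that the final number of cells is $e^{o(p)}$. Put $v=E(\tilde s|\text{cell})$ and $w=\tilde s-v$, so that $|w|_\infty\le\eta_n$. Applying Lemma A.1(ii) in each cell that is not wide gives
$$E\Psi_n(\tilde s)=E\{h_b(Z)G(Z^Tv+|w|N)\}+o(1),\tag{A.8}$$
where $(Z,N)$ is independent of $(v,w)$.

For a fixed $v_0\in B_R$, consider
$$\sup_{y\in B_{2R}}\{p^{-1/2}W(v_0+y)-m|y|^{1/2}\}.$$
By stationarity of increments and Lemma 3.3(i), its mean is $o(1)$ and does not depend on $v_0$. It is sub-Gaussian about its mean with variance proxy $3R/p$. Taking the maximum over the $e^{o(p)}$ values of $v$ shows that
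$$E\{p^{-1/2}W(\tilde s)-m|w|^{1/2}\}_+\to0.\tag{A.9}$$

*Conclusion.* By (A.8) and the definition of $J$,
$$J^*-EV_n(\tilde s)=\gamma E\{m|w|^{1/2}-p^{-1/2}W(\tilde s)\}+E\Big[\frac{h_b(Z)}{b_n}\{J^*-J(Z^Tv,|w|)\}\Big]+o(1).$$
The first term is at least $-o(1)$ by (A.9), and the second is nonnegative. Taking $\tilde s$ to be a maximizer of $V_n$ proves that $E\sup_{B_R}V_n\to J^*$.

Now suppose that $EV_n(\tilde s)\to J^*$. Then both terms tend to zero. Since $J$ has a unique, well-separated maximum, $|w|\to_P\rho^*$, and $Z^T(v-t^*e_0)\to0$ in probability under the law weighted by $h_b(Z)$. By C1, the latter forces $|v-t^*e_0|=o_P(1)$. The first term and (A.9) then give $p^{-1/2}W(\tilde s)\to_Pm\sqrt{\rho^*}$.

Thus $\tilde s$ is within $o_P(1)$ of $t^*e_0+\rho^*u$ for a unit vector $u$. Consider the Lévy Brownian motion
$$\tilde W(y)=\{W(t^*e_0+\rho^*y)-W(t^*e_0)\}/\sqrt{\rho^*}.$$
By (A.4), $p^{-1/2}\tilde W(u)\to_Pm$. Lemma 3.3(ii), applied to $\tilde W$ and the functions $y\mapsto F_n(t^*e_0+\rho^*y)/\rho^*$, completes the proof. $\Box$
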